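\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Gn}{\mathbb{G}_n}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\powser}[1]{[\![#1]\!]}
\newcommand{\tto}{\rightsquigarrow}
\newcommand{\co}{\colon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\colim}{colim}

\title{Finite Type $n$ Spectra Are $K(n)$-Local Summands of Classifying Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

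\begin{document}

\begin{abstract}
The character maps of Hopkins, Kuhn, and Ravenel and of Stapleton describe the height $n$ Morava $E$-theory of a finite group in terms of lower heights. They annihilate everything that is supported at the closed point of Lubin--Tate space. We show that for $n\geq 2$ anything can occur there: at every prime, every finite spectrum of type $n$ is $K(n)$-locally a retract of the classifying space of a finite $p$-group.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{hkr}, Hopkins, Kuhn, and Ravenel ask how much of Atiyah's description of the $K$-theory of a finite group \cite{atiyah} survives at higher chromatic heights. Let $E$ be Morava $E$-theory of height $n$ at the prime $p$. Put $u_0=p$ and $I_t=(u_0,\ldots,u_{t-1})\subset E_0$, so that $\m=I_n$ is the maximal ideal. When $n=1$ the module $E^*(BG)$ is free and even for every finite group $G$. For general $n$ the character map of \cite{hkr} computes $E^*(BG)$ after inverting $p$.

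Stapleton \cite{stapleton} extends this computation to every height $t<n$. He constructs an algebra $C_t$ over $\pi_0L_{K(t)}E$, flat over $E_0$ and with $C_t/I_t\neq0$, and a character map $\Phi^t_G$ that induces an isomorphism
\begin{equation}\label{character}
C_t\otimes_{E_0}E^*(BG)\;\cong\prod_{[\gamma\co\Z_p^{n-t}\to G]}C_t\otimes_{\pi_0L_{K(t)}E}(L_{K(t)}E)^*(BC_G(\gamma)).
\end{equation}
The product is over conjugacy classes of homomorphisms and $C_G(\gamma)$ is the centralizer. This isomorphism has since been extended to $\pi$-finite spaces and placed in more general frameworks \cite{lurie,ragimov}. However, $u_t$ is invertible in $C_t$, so a class killed by a power of $\m$ lies in the kernel of every $\Phi_G^t$. Character theory does not tell us what finite groups can do at height $n$ itself.

The original expectation was that they do very little. It is conjectured in \cite{hkr} that $K(n)^*(BG)$ is even, which would make $E^*(BG)$ free. This holds for many families of groups; see \cite{hkr,bs}. Kriz \cite{kriz} and Kriz and Lee \cite{krizlee} showed that it fails for the Sylow $p$-subgroup of $GL_4(\F_p)$ when $p$ is odd, and it has been suggested that it fails for most sufficiently complicated groups \cite{hms}. These examples are the closest earlier work that we know of. They show that $E^*(BG)$ need not be free, but they leave open which modules occur, and which spectra occur as summands of $L_{K(n)}\Sigma^\infty BG$.

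Recall that a $K(n)$-local spectrum is compact if and only if it is a retract of the localization of a finite spectrum of type $n$, and that this happens if and only if its $E$-cohomology has finite length \cite[Theorem 8.5]{hs}. We determine the compact summands of classifying spaces.

\begin{mainthm}
Let $p$ be any prime and let $n\geq2$. For every finite spectrum $Y$ of type $n$ there is a finite $p$-group $G$ such that $L_{K(n)}Y$ is a retract of $L_{K(n)}\Sigma^\infty BG$. Thus every compact $K(n)$-local spectrum is such a retract.
\end{mainthm}

The theorem is false for $n=1$, by Atiyah's result. The retraction is a map of spectra, so $E^*(Y)$ and $K(n)^*(Y)$ are summands of $E^*(BG)$ and $K(n)^*(BG)$ compatibly with all stable operations. Hence a property that passes to summands cannot hold for all finite groups unless it holds for all finite complexes of type $n$. One may compare the theorem of Kan and Thurston \cite{kt}, which realizes all ordinary homology by infinite groups. Here are three consequences.

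\begin{maincor}
Let $n\geq 2$.
\begin{enumerate}
\item The $K(n)$-localization of any spectrum with countably many cells is a $K(n)$-local sequential colimit of spectra $L_{K(n)}\Sigma^\infty BG_i$, with each $G_i$ a finite $p$-group.
\item Every $E$-module whose homotopy has finite length over $E_*$ is a retract of $E^{BG}$ for some finite $p$-group $G$.
\item There is a finite $p$-group $G$ such that each of $I_2,\ldots,I_n$ is an associated prime of both $E^0(BG)$ and $E^1(BG)$.
\end{enumerate}
\end{maincor}

We describe the proof. Finite groups are closed under products and extensions, but there is no evident way to attach a cell to one and obtain another. We therefore work modulo a large power of $\m$ and look for cell complexes among the summands of $\pi$-finite spaces.

A class $a\in H^n(BH;\Z/p^k)$ determines a unit $u_a\in E^0(BH)$. Using wreath products and character theory we construct a group carrying two independent classes with $(u_a-1)(u_b-1)=0$. This is the only place where $n\geq2$ is essential. From this relation we extract, over $E$, first a circle with a free action of a cyclic group, then the mapping cone of any finite covering, and then complete bipartite graphs with group actions. Right-angled Artin groups act on products of trees, and this lets us pass from graphs to arbitrary finite complexes. That passage tolerates a loss of dimension, provided the loss does not depend on the group. Descent from $E$ to the sphere causes just such a loss. Finally we replace $\pi$-finite spaces by finite $p$-groups.

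The units $u_a$ and the associated twists come from \cite{rw,hl} and are studied in \cite{sw,bcsy}. That a cyclic action which is not a permutation action produces odd classes is the mechanism behind Kriz's example. Our use of polyhedral products is in the tradition of \cite{kt,davis}. The groups we obtain are very large and we make no attempt to bound their orders.

\section{Approximation by $\pi$-Finite Spaces}

In this section we say what it means to approximate an equivariant spectrum by $\pi$-finite spaces, and we show that for compact objects a good enough approximation is exact. We then recall the units that drive the construction.

\subsection{The Approximable Objects}

Fix $p$ and $n\geq2$. We take $E$ to have residue field $\overline{\F}_p$ and write $\Sph$ for the $K(n)$-local sphere. Unless we say otherwise, spectra, smash products $\otimes$, and colimits are $K(n)$-localized. The letter $R$ stands for $\Sph$ or $E$. For a finite group $G$, let $\Mod_R(G)$ be the $\infty$-category of functors from $BG$ to $K(n)$-local $R$-modules. A $G$-space is a functor from $BG$ to spaces. For a $G$-space $X$ we write $R[X]=R\otimes\Sigma^\infty_+X$, and $R^X$ for its dual. We use two standard facts.

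\begin{enumerate}
\item[(A)] Limits and colimits of $K(n)$-local spectra over a $\pi$-finite space are naturally equivalent \cite{hl}; for $BG$ this is due to \cite{gs,hsa}. In particular $(-)^{hG}\simeq(-)_{hG}$. If $X$ is a $\pi$-finite $G$-space, then $R[X]$ is dualizable and $R^X\simeq R[X]$ in $\Mod_R(G)$.
\item[(B)] There is a tower $\cdots\to T_2\to T_1$ of generalized Moore spectra of type $n$, consisting of homotopy commutative and associative ring spectra and ring maps, such that the duals of the units give $\colim DT_j\simeq\Sph$. See \cite{hs} for the tower, and \cite{burklund} and \cite[Section 2.1]{lz} for the multiplications. Before localization $T=T_j$ is finite and connective, and $\pi_0T$ is a finite cyclic $p$-group. Moreover $E_*T=E_*/I_T$ for an $\m$-primary ideal $I_T$.
\end{enumerate}

Call an object of $\Mod_R(G)$ \emph{small} if it is the product of a finite spectrum of type $n$ and a dualizable object. By (A), small objects and their duals are compact.

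Let $T$ be one of the $T_j$. A \emph{$T$-map} $M\tto M'$ in $\Mod_R(G)$ is a homotopy class of maps $M\to T\otimes M'$. One should think of it as a map modulo $I_T$. The multiplication of $T$ makes the $T$-maps into an additive symmetric monoidal category, and every ordinary map gives a $T$-map. A retract in this category will be called a \emph{$T$-retract}. A $T$-map induces a map $T\otimes M\to T\otimes M'$. If this is an equivalence of underlying spectra, then the $T$-map is invertible by the Yoneda lemma.

\begin{lemma}\label{cofibers}
Let $f$ and $f'$ be ordinary maps. Suppose that there is a commutative diagram of $T$-maps
\[
\xymatrix{M_0\ar@{~>}[r]\ar[d]_f&M_0'\ar@{~>}[r]\ar[d]^{f'}&M_0\ar[d]^f\\
M_1\ar@{~>}[r]&M_1'\ar@{~>}[r]&M_1}
\]
whose horizontal composites are invertible. Then the cofiber of $f$ is a $T$-retract of the cofiber of $f'$.
\end{lemma}
\begin{proof}
The squares are maps from $f$ to $T\otimes f'$ and from $f'$ to $T\otimes f$. Extend them to maps of cofiber sequences and apply the five lemma to the composite.
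\end{proof}

\begin{defn}
An object $M\in\Mod_R(G)$ is \emph{approximable} if for every $j$ there is a $\pi$-finite $G$-space $X$ such that $M$ is a $T_j$-retract of $R[X]$.
\end{defn}

The objects $R[X]$ are closed under finite sums, tensor products, restriction along homomorphisms, and homotopy orbits or fixed points for a normal subgroup. The same therefore holds for approximable objects. By (A) the dual of a dualizable approximable object is approximable. Finally, $M$ is approximable as soon as it is, for each $j$, a $T_j$-retract of some approximable object. We use these remarks without comment.

\begin{lemma}\label{exact}
Let $M$ be small. There is a $j$ such that, whenever $M$ is a $T_j$-retract of an object $P$, it is a retract of $P$. In particular a small approximable object is a retract of $R[X]$ for a $\pi$-finite $G$-space $X$.
\end{lemma}
\begin{proof}
Write $\eta$ for the unit of $T_i$ and $\epsilon\co DT_i\to\Sph$ for its dual. Since $M$ and $DM$ are compact, there is an $i$ for which $\epsilon\otimes1\co DT_i\otimes M\to M$ has a section and $\eta\otimes1\co M\to T_i\otimes M$ has a retraction.

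The maps $1\otimes\epsilon$ and $\epsilon\otimes1$ from $DT_i\otimes DT_i$ to $DT_i$ agree in $\colim DT_j$, so they agree in $DT_j$ for some $j\geq i$. Let $q\co T_j\to T_i$ be the map in the tower. By duality the ring maps $q\otimes\eta$ and $\eta\otimes q$ from $T_j$ to $T_i\otimes T_i$ are homotopic. Multiplying them gives $q\otimes q=(q\otimes\eta)\mu$, where $\mu$ is the product of $T_j$.

Suppose that $a\co M\to T_j\otimes P$ and $b\co P\to T_j\otimes M$ satisfy $(\mu\otimes1)(1\otimes b)a=\eta\otimes1$. Their reductions $a'$ and $b'$ along $q$ then satisfy $(1\otimes b')a'=\eta\otimes\eta\otimes1$. Transposing the first factor of $T_i$ shows that
\[
(\eta\otimes1)(\epsilon\otimes1)\co DT_i\otimes M\longrightarrow T_i\otimes M
\]
factors through $P$. Now compose with the section and the retraction.
\end{proof}

\begin{lemma}\label{nilpotence}
Let $\mu\co M\to E$ be a map in $\Mod_E(G)$. Suppose that the underlying $E$-module of $M$ is finite free and that the underlying map is zero modulo $\m$. Then for each $T=T_j$ the $T$-map $\mu^{\otimes m}$ is zero for all large $m$.
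\end{lemma}
\begin{proof}
The dual of $\mu$ gives a sequence $E\to DM\to DM^{\otimes2}\to\cdots$. Its maps are zero modulo $\m$, so its $K(n)$-local colimit is zero. As $DT\otimes E$ is compact, the map $DT\otimes E\to DM^{\otimes m}$ is null for large $m$.
\end{proof}

\subsection{The Strict Units}

Let $A_k=\Z/p^k$, with generator $g$. Let $x\in E^0(BA_k)$ be the Euler class of the character $g\mapsto e^{2\pi i/p^k}$, so that $E^0(BA_k)=E_0\powser{x}/([p^k](x))$. We need the following calculation of Ravenel and Wilson \cite{rw}, in the form proved at all primes in \cite[Sections 2 and 3]{hl}.

\begin{enumerate}
\item[(C)] The homotopy of $E[K(A_k,n)]$ is even, and its $\pi_0$ is the Hopf algebra of $E_0$-valued functions on a cyclic group of order $p^k$. Modulo $\m$ it is generated as an algebra by the image of the cup product map $(BA_k)^n\to K(A_k,n)$.
\end{enumerate}

Thus $E[K(A_k,n)]$ is a product of $p^k$ copies of $E$ as an $E_\infty$-algebra. The projection to a factor indexed by a generator corresponds to an infinite loop map $u\co K(A_k,n)\to GL_1E$, and
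\[
E^0(K(A_k,n))=E_0[u]/(u^{p^k}-1).
\]
For $a\in H^n(X;A_k)$ write $u_a\in E^0(X)^\times$ for the pullback of $u$. Since $u$ is an infinite loop map, $a\mapsto u_a$ takes sums to products. It also takes transfers along finite coverings to multiplicative norms.

Delooping $u$ attaches to $\gamma\in H^{n+1}(BG;A_k)$ an invertible object $E_\gamma\in\Mod_E(G)$, with $E_{\gamma+\gamma'}\simeq E_\gamma\otimes E_{\gamma'}$. The universal example is the $E[K(A_k,n)]$-module $E$, which is a retract of the free module. So $E_\gamma$ is a retract of $E[K(A_k,n)]$, with $G$ acting on $K(A_k,n)$ through $\gamma$. In particular it is approximable.

Let $H$ be a finite group and $a\in H^n(BH;A_k)$. Let $y\in H^1(BA_k;A_k)$ be the tautological class. The product $ya$ is defined on $BA_k\wedge BH$, so $E_{ya}\in\Mod_E(A_k\times H)$ is trivialized on each factor. Restricting to $S^1\wedge BH$ shows that $g$ acts on the resulting object $E\in\Mod_E(H)$ by multiplication by $u_a^{\pm1}$. We choose the sign of the product to make this $u_a$.

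For classes $a_1,\ldots,a_m\in H^n(BH;A_k)$ define
\[
M(H;a_1,\ldots,a_m)=(E_{y_1a_1+\cdots+y_ma_m})^{hH}\in\Mod_E(A_k^m).
\]
This object is approximable. Its underlying module is $E^{BH}$, and the $i$th generator acts by multiplication by $u_{a_i}$. It is contravariant in $H$. Restriction to the trivial subgroup gives an equivariant map $\ev\co M(H;a_1,\ldots,a_m)\to E$.

\section{Circles and Graphs}

In this section we work over $E$. The goal is Proposition \ref{graphs}, which says that complete bipartite graphs are approximable. We first construct the groups that carry the approximations, then treat the circle, and then use the circle to form mapping cones.

\subsection{The Groups}

Fix $k\geq1$ and let $V=(A_{2k})^n$. The cup product of the $n$ coordinates, reduced modulo $p^k$, is a class in $H^n(BV;A_k)$. For $W=V^r$ let $\alpha\in H^n(BW;A_k)$ be the sum of these classes over the $r$ factors. Note that $\alpha$ is inflated from $W/p^k$. Put
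\[
\nu=1+u_\alpha+\cdots+u_\alpha^{p^k-1}\in E^0(BW).
\]
A nonequivariant $T$-map $\phi\co M(W;\alpha)\tto E$ has a transfer $\tr(\phi)$. This is an $A_k$-equivariant $T$-map whose underlying $T$-map is $\phi\circ\nu$.

\begin{lemma}\label{basepoint}
Given $k$ and $T$, there is an $r$ such that the $T$-map $\ev\co M(W;\alpha)\tto E$ is a transfer. Consequently $x\cdot\ev=0$ as an equivariant $T$-map, and $\ev=\phi\circ\nu$ nonequivariantly for some $\phi\co E^{BW}\tto E$.
\end{lemma}
\begin{proof}
The map $BV\to B(V/p^k)$ is onto in homology modulo $\m$, because $E^0(BA_{2k})$ is free over $E^0(BA_k)$. By (C) there is therefore a power $W_0$ of $V$ for which $\alpha\co BW_0\to K(A_k,n)$ is onto in homology modulo $\m$. Then $\nu$ is nonzero in the local algebra $E^0(BW_0)/\m$. Its annihilator lies in the augmentation ideal, so the augmentation factors through multiplication by $\nu$. Lifting gives a map $\phi_0\co E^{BW_0}\to E$ with $\ev\equiv\phi_0\circ\nu$ modulo $\m$.

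Thus $\ev=\tr(\phi_0)+\mu$ on $M(W_0;\alpha)$, where $\mu$ is as in Lemma \ref{nilpotence}. For $W=W_0^m$ we have $M(W;\alpha)\simeq M(W_0;\alpha)^{\otimes m}$, and $\ev$ becomes $(\tr(\phi_0)+\mu)^{\otimes m}$. By Frobenius reciprocity every term of the expansion other than $\mu^{\otimes m}$ is a transfer. That term vanishes as a $T$-map for large $m$. Finally, $x$ kills transfers because it restricts to zero on the trivial group.
\end{proof}

In the cohomology of the free product $W*W$, reduced classes from the two factors multiply to zero. The next lemma shows that for $u_\alpha-1$ this already happens in a finite group.

\begin{lemma}\label{orthogonal}
For any $k$ and $r$ there is a finite $p$-group $H$ with homomorphisms $i_1,i_2\co W\to H$ and $q_1,q_2\co H\to W$ such that $q_1i_1$ and $q_2i_2$ are the identity, $q_1i_2$ and $q_2i_1$ are trivial, and
\[
q_1^*(u_\alpha-1)\cdot q_2^*(u_\alpha-1)=0\quad\text{in }E^0(BH).
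\]
\end{lemma}
\begin{proof}
Let $A=A_{2k}$ and consider $W\wr A=W^A\rtimes A$. Let $\sigma\co W\wr A\to W$ be the sum of the coordinates in $W^A$, and let $\rho\co W\wr A\to A\to A_k$ be the projection. We claim that
\begin{equation}\label{wreath}
\sigma^*(u_\alpha-1)\cdot\rho^*x=0.
\end{equation}
If $\mathcal B$ is a basis of $E^0(BW)$, then $(E^{BW})^{\otimes A}\simeq E[\mathcal B^A]$ in $\Mod_E(A)$. So $E^0(B(W\wr A))$ is a sum of modules $E^0(BA')$ with $A'\subseteq A$, and it is torsion-free. By \cite[Theorem C]{hkr} it is enough to check that the character of the product vanishes. We show that for each $f\co\Z_p^n\to W\wr A$ the product pulls back to zero on $(\Z/p^l)^n$ for large $l$.

This is clear if $\rho f$ is trivial. Otherwise the image $A'$ of $\Z_p^n$ in $A$ has order greater than $p^k$. Write $\Z_p^n=\Z_p\gamma\oplus\Lambda$, where $\Lambda$ maps to zero in $A$. The elements of $f(\Lambda)\subset W^A$ commute with $f(\gamma)$, so they are constant on the cosets of $A'$. Hence $\sigma f(\Lambda)\subseteq p^kW$, and the map $\Z_p^n\to W/p^k$ factors through $\Z_p$. The continuous cohomology $H^n(\Z_p;A_k)$ vanishes because $n\geq2$. So $\alpha$ pulls back to zero for large $l$, and $u_\alpha$ pulls back to $1$. This proves \eqref{wreath}.

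Let $\chi$ run over the $nr$ coordinates $W\to A$. Define $H$ to be the group of tuples
\[
(w_1,w_2,(h_\chi))\in W\times W\times\prod_\chi W\wr A
\]
such that $h_\chi$ maps to $(w_1,\chi(w_2))\in W\times A$. Let $q_1$ and $q_2$ be the first two projections. For $i_1(w)$ take every $h_\chi$ to be the element of $W^A$ supported at $0$ with value $w$. For $i_2(w)$ take $h_\chi=\chi(w)\in A$.

By \eqref{wreath}, the class $q_1^*(u_\alpha-1)$ kills $q_2^*$ of the Euler class of each reduced coordinate $W\to A_k$. The ideal generated by these Euler classes contains $u_\alpha-1$, since that class is inflated from the augmentation ideal of $E^0(B(W/p^k))$.
\end{proof}

\subsection{The Circle}

Let $S^1_m$ be the unit circle with $g\in A_m$ acting by $e^{2\pi i/p^m}$. Its cell structure and the Gysin sequence give cofiber sequences
\begin{equation}\label{twosequences}
E[A_m]\xrightarrow{g-1}E[A_m]\longrightarrow E[S^1_m],\qquad
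E[S^1_m]\xrightarrow{\ \epsilon\ }E\xrightarrow{\ x\ }E
\end{equation}
in $\Mod_E(A_m)$, where we have used the periodicity of $E$. The first describes the maps out of $E[S^1_m]$ and the second describes the maps into it.

\begin{prop}\label{circle}
For every $m\geq1$ the object $E[S^1_m]\in\Mod_E(A_m)$ is approximable.
\end{prop}
\begin{proof}
Fix $T$. Choose $c$ with $p^c=0$ in $\pi_0T$ and put $k=m+c$. Take $W$ from Lemma \ref{basepoint} and $H$ from Lemma \ref{orthogonal}, and let
\[
M=M(H;q_1^*\alpha,q_2^*\alpha)\in\Mod_E(A_k\times A_k).
\]
Restriction along $i_1$ factors $\ev\co M\to E$ through $M(W;\alpha)$, with the group acting through its first factor. So $x_1\cdot\ev=0$ as a $T$-map. In the same way $x_2\cdot\ev=0$.

Let $\Delta$ be the kernel of the addition $A_k\times A_k\to A_k$, and let $M'=M_{h\Delta}\in\Mod_E(A_k)$. This object is approximable. The map $\ev$ is adjoint to a map $\ev'\co M'\to E$. The pullback of $x$ along the addition lies in the ideal $(x_1,x_2)$, so $x\cdot\ev'=0$ as a $T$-map.

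Let $v\in\pi_0M'$ be the image of $1\in E^0(BH)=\pi_0M$. Then $\ev'(v)=1$. Both generators of $A_k\times A_k$ map to $g$, so Lemma \ref{orthogonal} gives $(g-1)^2v=0$. Therefore
\[
(g^{p^c}-1)v=p^c(g-1)v,
\]
and this is zero in $\pi_0(T\otimes M')$.

Now restrict to the subgroup $A_m\subset A_k$ generated by $g^{p^c}$. The class $x$ restricts to the class of the same name. By \eqref{twosequences}, $v$ extends to a $T$-map $a\co E[S^1_m]\tto M'$ and $\ev'$ lifts to a $T$-map $b\co M'\tto E[S^1_m]$. It remains to show that $ba$ is invertible.

The homotopy orbit space of $S^1_m$ is a circle, and $T\otimes E$ is even. So a $T$-map $E[S^1_m]\tto E$ is determined by its value at a point, and $\epsilon ba=\epsilon$. Thus $ba$ extends to a $T$-endomorphism of the second sequence in \eqref{twosequences} that is the identity in the middle. Its third component is an element
\[
z\in(E_0/I_T)\powser{x}/([p^m](x))
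\]
with $zx=x$. This ring is local and $x$ is nonzero in it, so $z$ is a unit. The five lemma finishes the proof.
\end{proof}

Forgetting the action, we find that $\Sigma E$ is approximable. By periodicity, approximable objects over $E$ are closed under suspension and desuspension. We also obtain our first mapping cones.

\begin{cor}\label{unitcone}
Let $G$ be a finite group and $b\in H^n(BG;A_k)$. The cofiber of $u_b-1\co E\to E$ in $\Mod_E(G)$ is approximable.
\end{cor}
\begin{proof}
By the first sequence in \eqref{twosequences} this cofiber is $(E[S^1_k]\otimes E_{yb})_{hA_k}$.
\end{proof}

\subsection{The Graphs}

We will use the multiplicative norms of the $E_\infty$-ring $E$; see \cite{bmms}. Let $X$ be a $G$-space, $S$ a finite $G$-set, and $f\in E^0((X\times S)_{hG})$. If $U\subseteq S$ is invariant under a subgroup $G'$, write $f^U\in E^0(X_{hG'})$ for the norm of $f$ along $(X\times U)_{hG'}\to X_{hG'}$. This is multiplicative in $f$ and takes disjoint unions to products. It also satisfies the binomial formula
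\begin{equation}\label{binomial}
(f+f')^U=\sum_{[U']}\tr_{G'_{U'}}^{G'}\big(f^{U'}\cdot(f')^{U\setminus U'}\big),
\end{equation}
where the sum is over the $G'$-orbits of subsets $U'\subseteq U$.

\begin{prop}\label{covers}
Let $G$ be a finite $p$-group and $S$ a finite $G$-set. The cofiber of the diagonal $\delta\co E\to E^S$ is approximable.
\end{prop}
\begin{proof}
Fix $T$. For a subgroup $G'$ and a nonempty $G'$-invariant subset $U\subseteq S$, the norm $p^U\in E^0(BG')$ restricts to $p^{|U|}\in\m$ on the trivial group. By Lemma \ref{nilpotence} we can choose $c$ such that all of the finitely many classes $(p^U)^c$ vanish in $(T\otimes E)$-cohomology, and such that $p^c=0$ in $\pi_0T$. Put $k=2c$. Take $W$ and $H$ from Lemmas \ref{basepoint} and \ref{orthogonal}.

Let $H_S$ be the group of tuples $((w_s),(h_{s,s'}))$, indexed by the elements of $S$ and the ordered pairs of distinct elements, in which $h_{s,s'}\in H$ maps to $(w_s,w_{s'})\in W\times W$. The group $G$ acts by permuting the indices. Let $q_s\co H_S\to W$ be the projection to $w_s$. Define $i_s\co W\to H_S$ by taking $w_s=w$, $h_{s,s'}=i_1(w)$, $h_{s',s}=i_2(w)$, and all other coordinates trivial. Both families are $G$-equivariant, and $q_{s'}i_s$ is trivial for $s'\neq s$.

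Let $X$ be the $G$-space $BH_S$. The classes $q_s^*\alpha$ form a class $a\in H^n((X\times S)_{hG};A_k)$. Put $t=u_a-1$, and write $t_s\in E^0(X_{hG_s})$ for its component at $s$. For $s\neq s'$ the coordinate $h_{s,s'}$ is a homomorphism $H_S\rtimes(G_s\cap G_{s'})\to H$. Hence
\begin{equation}\label{pair}
t_st_{s'}=0\quad\text{in }E^0(X_{h(G_s\cap G_{s'})}).
\end{equation}

We first show that $(t^2)^U=0$ in $E^0(X_{hG'})$ whenever $|U|\geq2$. If $G'$ acts trivially on $U$, this follows from \eqref{pair}. Otherwise choose $s\in U$ whose stabilizer $G_0$ in $G'$ is proper. Choose $G_1\subseteq G'$ containing $G_0$ as a normal subgroup of index $p$, and an element $h\in G_1\setminus G_0$. The group $G_0$ fixes $s$ and $hs$. The classes $t_s$ and $t_{hs}$ are conjugate under $h$, so they have the same norm to $G_1$. Therefore
\[
N_{G_0}^{G_1}(t_s^2)=N_{G_0}^{G_1}(t_st_{hs})=0.
\]
The class $(t^2)^U$ is a multiple of the norm of this element to $G'$, so it vanishes.

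Now let $\tau=u_a^{p^c}-1$, which has the form $p^ct+t^2f$. Expand $\tau^U$ by \eqref{binomial}, with $|U|\geq2$. The term with $U'=\emptyset$ is zero by the previous paragraph. Every other term is the transfer of a multiple of $(p^{U'})^c$. So $\tau^U$ vanishes in $(T\otimes E)$-cohomology. Let $b\in H^n(X_{hG};A_k)$ be the transfer of $p^ca$. Then $u_b=(\tau+1)^S$, and a second use of \eqref{binomial} gives
\begin{equation}\label{linear}
u_b-1=\tr(\tau)\quad\text{in }(T\otimes E)^0(X_{hG}).
\end{equation}

Next we need a functional on $E^{BW}$. Since $k=2c$, the element $\nu$ lies in the ideal $(u_\alpha^{p^c}-1,\,p^c)$. By Lemma \ref{basepoint} there is a $T$-map $\lambda\co E^{BW}\tto E$ such that
\begin{equation}\label{functional}
\lambda\circ(u_\alpha^{p^c}-1)=\ev.
\end{equation}

Consider the following diagram in $\Mod_E(G)$:
\[
\xymatrix@C=3.5em{E\ar[r]^{1}\ar[d]_\delta&E^X\ar[r]^{\ev}\ar[d]^{u_b-1}&E\ar[d]^\delta\\
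E^S\ar[r]^{\tilde\tau}&E^X\ar@{~>}[r]^{\tilde\lambda}&E^S.}
\]
Here $\tilde\tau\co E^S\simeq E[S]\to E^X$ is adjoint to $\tau$, and $\tilde\lambda$ has the $G_s$-equivariant components $\lambda\circ i_s^*$. The left square commutes as a square of $T$-maps by \eqref{linear}. The right square can be checked on the component at $s$, equivariantly for $G_s$. By the double coset formula, $b$ restricts along $i_s$ to $p^c\alpha$ on $BW\times BG_s$. So this square commutes by \eqref{functional}.

The upper composite is the identity. The underlying matrix of the lower composite has entries $\lambda(i_s^*\tau_{s'})$, and it is the identity matrix by \eqref{functional}. By Lemma \ref{cofibers}, the cofiber of $\delta$ is a $T$-retract of the cofiber of the middle map. The latter is approximable: apply Corollary \ref{unitcone} to $H_S\rtimes G$ and take homotopy fixed points for $H_S$.
\end{proof}

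For a finite $G$-set $S$ let $S^{*c}$ be the join of $c$ copies of $S$. This is a $G$-complex of dimension at most $c-1$, and $S^{*2}$ is a complete bipartite graph.

\begin{prop}\label{graphs}
For every finite $p$-group $G$ and finite $G$-set $S$, the object $E[S^{*2}]$ is approximable.
\end{prop}
\begin{proof}
Let $\cV=S\sqcup S$ and $\cE=S\times S$ be the sets of vertices and edges. After changing the sign on one copy of $S$, the dual of $E[S^{*2}]$ is the fiber of the map $\partial\co E^{\cV}\to E^{\cE}$ that adds the values at the two ends of an edge. It suffices to show that the cofiber of $\partial$ is approximable.

Fix $T$ and let $A=A_k$, where $p^k=0$ in $\pi_0T$. Taking the coefficient of $x$ is then a well-defined $T$-map $d\co E^{BA}\tto E$. Let $\iota_v\co A\to A^{\cV}$ be the inclusion of the coordinate $v$, and put $\iota_e=\iota_v+\iota_{v'}$ for an edge $e$ with ends $v$ and $v'$. Consider the diagram
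\[
\xymatrix@C=4em{E^{\cV}\ar[r]^-{(x_v)}\ar[d]_\partial&E^{BA^{\cV}}\ar@{~>}[r]^-{(d\iota_v^*)}\ar[d]^{(\iota_e^*)}&E^{\cV}\ar[d]^\partial\\
E^{\cE}\ar[r]^-{x}&E^{\cE\times BA}\ar@{~>}[r]^-{d}&E^{\cE}.}
\]
The two composites in the left square are classes in $E^0((\cV\times\cE)_{hG}\times BA)$. On the component of $(v,e)$, both are $x$ if $v$ is an end of $e$ and both are zero otherwise.

On the component at $e$, both composites in the right square factor through restriction to the subgroup $A\times A$ given by the ends of $e$. The stabilizer of $e$ acts trivially on this subgroup. The square commutes because the linear coefficient of $f(x,x)$ is the sum of those of $f(x,0)$ and $f(0,x)$. Both horizontal composites are the identity on underlying modules.

Let $S'=\coprod_e A^{\cV}/\iota_e(A)$, which is a set with an action of $A^{\cV}\rtimes G$. The middle map is obtained from $\delta\co E\to E^{S'}$ by taking homotopy fixed points for $A^{\cV}$. Now apply Proposition \ref{covers} and Lemma \ref{cofibers}.
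\end{proof}

\section{Finite Spectra as Summands}

We now prove the main theorem. The passage from graphs to finite spectra is made twice. It is made first over $E$, and the result is used to descend Proposition \ref{graphs} to the sphere in a weaker form. The following definition records what is needed both times.

\begin{defn}
Let $c\geq2$. We say that \emph{graphs are $c$-approximable over $R$} if, for every finite $p$-group $G$, every finite $G$-set $S$, and every $T=T_j$, the inclusion $R[S^{*2}]\to R[S^{*c}]$ is a composite of $T$-maps
\[
R[S^{*2}]\tto R[X]\tto R[S^{*c}]
\]
for some $\pi$-finite $G$-space $X$.
\end{defn}

It is essential that $c$ does not depend on $G$. By Proposition \ref{graphs}, graphs are $2$-approximable over $E$.

\subsection{The Topological Part}

\begin{prop}\label{artin}
Suppose that graphs are $c$-approximable over $R$ for some $c$. Then for every finite spectrum $Y$ of type $n$ there is a $\pi$-finite space $X$ such that $R\otimes Y$ is a retract of $R[X]$.
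\end{prop}
\begin{proof}
By the periodicity theorem \cite{hsmith}, $Y$ is $K(n)$-equivalent to arbitrarily high suspensions of itself. So we may assume that $Y=\Sigma^\infty\Sigma|K|$ for a finite simplicial complex $K$. After barycentric subdivision, $K$ is a flag complex with vertices $1,\ldots,m$. For a pair of spaces $(B,B')$, let $(B,B')^K\subseteq B^m$ consist of the points whose coordinates outside $B'$ are indexed by a simplex of $K$.

Let $\Gamma$ be the right-angled Artin group of $K$. It has one generator for each vertex, and adjacent generators commute. Its classifying space is $(S^1,1)^K$; see \cite{charney}. Put
\[
\Gamma^{(0)}=\Gamma,\qquad\Gamma^{(i+1)}=(\Gamma^{(i)})^p[\Gamma^{(i)},\Gamma^{(i)}].
\]
These subgroups are fully invariant, and they are cofinal among the normal subgroups of $p$-power index. Write $\Pi=\Gamma^{(1)}$ and $Q_i=\Pi/\Gamma^{(i)}$.

The covering space $B\Pi$ is $(S^1,\mu_p)^K$, where $\mu_p$ is the set of $p$th roots of unity. The pair $(S^1,\mu_p)$ retracts onto an arc and its endpoints, so $B\Pi$ retracts onto $(D^1,S^0)^K$. By \cite[Theorem 2.21]{bbcg}, $\Sigma|K|$ is a stable summand of the latter space. Hence $R\otimes Y$ is a retract of $R[B\Pi]$. By Lemma \ref{exact} it suffices to show that $R[B\Pi]$ is approximable.

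Fix $T$ and put $d=m(c-1)$. We claim that for every $i\geq1$ the map $B\Pi\to BQ_i$ factors through a complex $Z_i$ of dimension at most $d$, in such a way that $R[B\Pi]\to R[Z_i]$ is a composite of $T$-maps through some $R[X]$ with $X$ $\pi$-finite.

Let $\Gamma_l$ be the subgroup generated by the first $l$ generators. Killing the other generators defines a retraction $r_l\co\Gamma\to\Gamma_l$. Let $G=\Gamma/\Gamma^{(i)}$ and let $G_l$ be the image of $\Gamma_l$. Since $\Gamma^{(i)}$ is fully invariant, $r_l$ descends to a retraction $G\to G_l$. Let $G$ act on $S_l=G_l/G_{l-1}$ through $r_l$.

The group $\Gamma_l$ is an HNN extension of $\Gamma_{l-1}$. It therefore acts on an oriented tree $\mathcal T_l$ with vertex set $\Gamma_l/\Gamma_{l-1}$, and $\Gamma$ acts on $\mathcal T_l$ through $r_l$. There is an equivariant map $\mathcal T_l\to S_l^{*2}$. It sends a vertex to its image in the first copy of $S_l$, and the midpoint of an edge to the image of its initial vertex in the second copy. The product of the trees is contractible, so we obtain $\Gamma$-maps
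\[
E\Gamma\longrightarrow\prod_{l=1}^m\mathcal T_l\longrightarrow\prod_{l=1}^mS_l^{*2}\longrightarrow\prod_{l=1}^mS_l^{*c}.
\]

The group $G$ acts freely on the last space. Indeed, if $h$ fixes a point of it, then $h$ fixes a point of each $S_l$. Suppose inductively that $r_{l-1}(h)=1$. The element $r_l(h)$ is conjugate to some $h'\in G_{l-1}$, and applying $r_{l-1}$ shows that $h'=1$. So $r_l(h)=1$, and finally $h=r_m(h)=1$.

Let $Z_i=(\prod S_l^{*c})/Q_i$, which has dimension at most $d$. Passing to homotopy orbits factors $B\Pi\to BQ_i$ as
\[
B\Pi\longrightarrow\Big(\prod S_l^{*2}\Big)_{hQ_i}\longrightarrow Z_i\longrightarrow BQ_i.
\]
Apply the hypothesis to each $S_l$, take the tensor product, and pass to homotopy orbits for $Q_i$. This factors the middle map as required and proves the claim.

It remains to find an $i$ for which $R[B\Pi]\to R[Z_i]$ has a left inverse as a $T$-map. For this we work with unlocalized spectra. Lorensen \cite[Theorem 2.6]{lorensen} shows that $\Gamma$ has the same mod $p$ cohomology as its pro-$p$ completion. The same then holds with coefficients in $\F_p[\Gamma/\Pi]$, which has a finite filtration by trivial modules. By Shapiro's lemma,
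\[
\colim_iH^*(BQ_i;\F_p)\cong H^*(B\Pi;\F_p).
\]
Let $L=T\wedge\Sigma^\infty_+B\Pi$. This spectrum is connective and its homotopy groups are finite $p$-groups. So the displayed isomorphism also holds for the cohomology theory $\tau_{\leq d}L$. On complexes of dimension at most $d$, such as $B\Pi$ and $Z_i$, the theories $L$ and $\tau_{\leq d}L$ agree in degree zero. The tautological class in $L^0(B\Pi)$ therefore comes from $(\tau_{\leq d}L)^0(BQ_i)$ for some $i$, and hence from $L^0(Z_i)$. The resulting map $\Sigma^\infty_+Z_i\to T\wedge\Sigma^\infty_+B\Pi$ gives the left inverse.
\end{proof}

\begin{cor}\label{linearthm}
Let $G$ be a finite $p$-group, $S$ a finite $G$-set, and $T=T_j$. Then $T\otimes E[S^{*2}]$ is a retract of $E[X]$ for some $\pi$-finite $G$-space $X$.
\end{cor}
\begin{proof}
By Propositions \ref{graphs} and \ref{artin}, the module $E\otimes T$ is approximable. So $T\otimes E[S^{*2}]$ is approximable. It is also small, and Lemma \ref{exact} applies.
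\end{proof}

\subsection{The Descent}

Corollary \ref{linearthm} provides two $E$-linear maps, an inclusion and a retraction. We descend them by different methods. For the inclusion we approximate the spectrum $E$ itself by finite groups.

By (A), the transfer $\Sph[BA_1]\to\Sph$ is identified with the restriction $\Sph^{BA_1}\to\Sph$. So there is a class $\zeta\in\pi_0\Sph[BA_1]$ whose transfer is $1$.

\begin{lemma}\label{reach}
Every map from a compact $K(n)$-local spectrum to $E$ factors through $\Sph[X]$ for some $\pi$-finite space $X$.
\end{lemma}
\begin{proof}
The targets with this factorization property are closed under finite sums, retracts, and filtered colimits. The Becker--Gottlieb transfer \cite{bg} makes $\Sph[BU(m)]$ a retract of
\[
\Sph[B(U(1)\wr\Sigma_m)]\simeq\colim_k\Sph[B(A_k\wr\Sigma_m)].
\]
So the ring $\Sph[BU]$ has the property. So does $\Sph[BU][b^{-1}]$ for any $b\in\pi_0\Sph[BU]$.

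Let $q=p^n$. Let $f_l\co BA_1\to BU$ classify $l$ times the standard character, and put
\[
b=\sum_{l=0}^{q-1}(-1)^{q-1-l}\binom{q-1}{l}(f_l)_*\zeta.
\]
We compute its Hurewicz image modulo $\m$. The homology of $BU$ is polynomial on the usual classes $\beta_1,\beta_2,\ldots$, and $E^0(BA_1)/\m=\overline{\F}_p[x]/(x^q)$. On homology $f_l$ is given by pairing with $f^l$, where $f=1+\beta_1x+\beta_2x^2+\cdots$. So $b$ maps to
\[
\langle(f-1)^{q-1},\zeta\rangle=\beta_1^{q-1}\langle x^{q-1},\zeta\rangle.
\]
The class $\tr(1)\in E^0(BA_1)/\m$ is killed by $x$, so it is a multiple of $x^{q-1}$. It pairs with $\zeta$ to give $1$. Thus $b$ maps to a nonzero multiple of $\beta_1^{q-1}$.

It follows that inverting $b$ has the same effect $K(n)$-locally as inverting the Bott class. By Snaith's theorem \cite{snaith}, $\Sph[BU][b^{-1}]$ is the localization of $\bigvee_{i\in\Z}\Sigma^{2i}MU$. Hence finite sums of even suspensions of $MU$ have the property. If $Y$ is a finite spectrum, then $E_*(DY)=E_*\otimes_{MU_*}MU_*(DY)$ by Landweber exactness. So every map $Y\to E$ factors through such a sum.
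\end{proof}

For the retraction we average over the extended Morava stabilizer group $\Gn$. The average has to be multiplicative, since the orbits may have order divisible by $p$. We use the following facts.

\begin{enumerate}
\item[(D)] Let $\overline E$ be the fiber of $\Sph\to E$. By the theorem of Hopkins and Ravenel there is an $\ell$, depending only on $p$ and $n$, such that $\overline E^{\otimes\ell}\to\Sph$ is null; see \cite[Chapter 8]{ravenel} and \cite{mathew}. If $B=T_j\otimes B'$ for a $K(n)$-local spectrum $B'$, then $E_*B$ is a discrete $\Gn$-module, and its invariants form the zero line of the $E$-based Adams spectral sequence of $B$; see \cite{hovey}.
\end{enumerate}

There are two consequences. First, an external product of $\ell$ homotopy classes with zero $E$-Hurewicz image is zero. Second, suppose that $B$ is as in (D) and is a homotopy commutative ring, and let $\theta\in E_0B$ be invariant. Then some power of $\theta$ lifts to $\pi_0B$. Indeed, the spectral sequence is killed by a power of $p$, and by (D) it has only finitely many pages with nonzero differentials. The Leibniz rule then shows that $\theta^{p^a}$ survives for large $a$, as in \cite{hsmith}.

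\begin{prop}\label{descent}
Graphs are $(2\ell+2)$-approximable over $\Sph$.
\end{prop}
\begin{proof}
Fix $G$, $S$, and $T$, and let $J=S^{*2}$. Form the cofiber sequence
\[
\Sph[J]\xrightarrow{\ \epsilon\ }\Sph\xrightarrow{\ e\ }\widetilde J.
\]
The fiber of $e^{\otimes i}\co\Sph\to\widetilde J^{\otimes i}$ is $\Sph[J^{*i}]$.

By Corollary \ref{linearthm} the unit map factors in $\Mod_\Sph(G)$ as
\[
T\otimes\Sph[J]\longrightarrow E\otimes\Sph[X]\longrightarrow E\otimes T\otimes\Sph[J].
\]
The first arrow is adjoint to a map $(T\otimes\Sph[J]\otimes\Sph^X)_{hG}\to E$ with compact source. By Lemma \ref{reach} the first arrow factors through $P=\Sph[X'\times X]$ for some $\pi$-finite $X'$. Precomposing with the unit of $T$ and postcomposing with $\epsilon$, we obtain equivariant maps
\[
\sigma\co\Sph[J]\longrightarrow P,\qquad\theta\co P\longrightarrow E\otimes T
\]
such that $\theta\sigma=1$ in $(E\otimes T)^0(J_{hG})$ and $e\theta=0$.

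Let $F=\bigoplus_{m\geq0}(DP^{\otimes m})_{h\Sigma_m}$ be the free commutative algebra on $DP$ in $\Mod_\Sph(G)$. The dual of $\sigma$ extends to a map of algebras $\psi\co F\to\Sph^J$. Put
\[
B_i=T\otimes(F\otimes\widetilde J^{\otimes i})^{hG}.
\]
Then $B_0$ is a homotopy commutative ring, there are $B_0$-bilinear products $B_i\otimes B_{i'}\to B_{i+i'}$, and $e$ defines an element of $\pi_0B_1$. By (A) we may regard $\theta$ as an element of $E_0B_0$. It satisfies $\psi(\theta)=1$ and $e\theta=0$. The same equations hold for each of its finitely many $\Gn$-conjugates $\theta'$. Therefore
\[
\theta_1=1-\prod_{\theta'}(1-\theta')
\]
is an invariant element with $\psi(\theta_1)=1$ and $e\theta_1=0$.

Let $\theta_2\in\pi_0B_0$ lift a power of $\theta_1$. The classes $\psi(\theta_2)-1$ and $e\theta_2$ have zero Hurewicz image, so their $\ell$th powers vanish. The ring $T^0(J_{hG})$ is killed by a power of $p$. Hence $\theta_3=\theta_2^{p^a}$ satisfies
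\[
\psi(\theta_3)=1,\qquad e^\ell\theta_3=0
\]
for large $a$. By compactness $\theta_3$ lies in the summand of $B_0$ given by a finite partial sum $F'$ of $F$. By (A), $DF'\simeq\Sph[X'']$ for a $\pi$-finite $G$-space $X''$.

Dualizing gives a map $\sigma'\co\Sph[J]\to\Sph[X'']$ and a $T$-map $\theta_3\co\Sph[X'']\tto\Sph$, with $\theta_3\sigma'=\epsilon$ and $e^{\otimes\ell}\theta_3=0$. Choose a lift $\beta\co\Sph[X'']\tto\Sph[J^{*\ell}]$ of $\theta_3$. Both $\beta\sigma'$ and the inclusion of $\Sph[J]$ are lifts of $\epsilon$. So their difference comes from a $T$-map $\Sph[J]\tto\Sigma^{-1}\widetilde J^{\otimes\ell}$. Passing to $J^{*(\ell+1)}$ multiplies this $T$-map by $e$. But $e\otimes\Sph[J]$ is null, because the diagonal splits the projection $\Sph[J\times J]\to\Sph[J]$. Thus $\beta\sigma'$ agrees with the inclusion in $J^{*(\ell+1)}=S^{*(2\ell+2)}$.
\end{proof}

\subsection{The Retraction}

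It remains to remove the higher homotopy groups.

\begin{prop}\label{truncate}
Let $Y$ be a finite spectrum of type $n$ that is a retract of $\Sph[X]$, where $X$ is $\pi$-finite and $d$-truncated for some $d\geq2$. Then $Y$ is a retract of $\Sph[X']$, where $X'$ is $\pi$-finite and $(d-1)$-truncated.
\end{prop}
\begin{proof}
Let $T=T_j$, with $j$ given by Lemma \ref{exact} for $Y$. By compactness the inclusion of $Y$ factors through $\Sph[Z]$ for some finite complex $Z\to X$. It is enough to construct a map $X'\to X$ and a $T$-map $\Sph[Z]\tto\Sph[X']$ over $\Sph[X]$. We do this with unlocalized spectra.

Let $O\to X$ be a finite set of points meeting every component, and let $O_z$ be its homotopy fiber over $z\in X$. For $m\geq1$ the space
\[
X_m=(O\times_X\cdots\times_XO)_{h\Sigma_m}
\]
is $\pi$-finite and $(d-1)$-truncated. Its fiber over $z$ is $(O_z^m)_{h\Sigma_m}$. The spectra
\[
F_z=T\wedge\Sigma^\infty_+\coprod_{m\geq0}(O_z^m)_{h\Sigma_m}
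\]
form a local system of graded homotopy commutative rings. Collapsing the disjoint union to a point gives a ring map $F_z\to T$. The ring $\pi_0F_z$ is polynomial over $\pi_0T$ on the finite nonempty set $\pi_0O_z$. The product of all the generators is invariant under monodromy and maps to $1$, so it defines a class $\omega\in H^0(Z;\pi_0F)$.

The Atiyah--Hirzebruch spectral sequence for the sections of $F$ over $Z$ is multiplicative, has finitely many columns, and is killed by a power of $p$. By the Leibniz rule a power of $\omega$ survives. This gives a section of $F$ over $Z$ that lies in the summands with $1\leq m\leq m_0$, for some $m_0$. Its image in $T^0(Z)$ is $1$ at every point and is therefore a unit. After dividing by this unit we may assume that the image is $1$. Taking the colimit over $Z$ gives the required lift, with $X'=\coprod_{1\leq m\leq m_0}X_m$.
\end{proof}

\begin{proof}[Proof of the Theorem]
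By Propositions \ref{descent} and \ref{artin}, $Y$ is a retract of $\Sph[X]$ for a $\pi$-finite space $X$. By Proposition \ref{truncate} we may take $X$ to be a finite disjoint union of classifying spaces of finite groups. The transfer allows us to replace each group by a Sylow $p$-subgroup $P$, and $\Sph[BP]\simeq\Sph\oplus\Sigma^\infty BP$.

The sphere $\Sph$ is itself a retract of $\Sigma^\infty BA_1$. To see this, write $\zeta$ as a multiple $a$ of the base point plus a reduced class $\tilde\zeta$. The transfer of $\tilde\zeta$ is $1-pa$, which is a unit in $\pi_0\Sph$.

Thus $Y$ is a retract of a finite sum $\bigoplus\Sigma^\infty BP_i$ in which each $P_i$ is a finite $p$-group. This sum is a retract of $\Sigma^\infty BG$ for $G=\prod P_i$.
\end{proof}

\begin{proof}[Proof of the Corollary]
(1) Write the spectrum as a sequential colimit of finite spectra $Y_j$. Its localization is the colimit of the compact objects $DT_j\otimes Y_j$. By the theorem the identity of the $j$th term factors through some $\Sigma^\infty BG_j$. Interleaving the two sequences gives the result.

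(2) Let $M$ be such a module. It is perfect because $E_*$ is regular, and it is a retract of its Koszul complex on high powers of $u_0,\ldots,u_{n-1}$. So it is a compact $K(n)$-local $E$-module. The ring $\pi_0(E\otimes E)$ consists of the continuous functions $\Gn\to E_0$, and the multiplication of $E$ is evaluation at the identity \cite{hovey}. Hence $E$ is the filtered colimit of the summands of $E\otimes E$ cut out by the open subgroups of $\Gn$. It follows that $M$ is a filtered colimit of summands of the extended module $E\otimes M$. By compactness $M$ is a retract of $E\otimes M$, and then of $E\otimes Y$ for some compact $K(n)$-local spectrum $Y$. By the theorem $M$ is a retract of some $E[BG]\simeq E^{BG}$.

(3) For $2\leq t\leq n$ let $Y_t$ be the wedge of a generalized Moore spectrum of type $t$ and its suspension. Both $E^0(Y_t)$ and $E^1(Y_t)$ contain a copy of $E_0/I_t$. Apply the theorem at each height $t$ and let $G$ be the product of the resulting groups. Then $Y_t$ is a $K(t)$-local retract of $BG$ for every $t$. This settles the case $t=n$.

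Let $t<n$, let $i\in\{0,1\}$, and let $M\subseteq E^i(BG)$ be the submodule killed by $I_t$. It is finitely generated. The factor of \eqref{character} indexed by the trivial homomorphism has $C_t\otimes_{E_0}E^*(Y_t)$ as a summand. By flatness, $C_t\otimes_{E_0}M$ therefore contains a copy of $C_t/I_t$. If $I_t$ were not an associated prime, then some $f\notin I_t$ would kill $M$. This is impossible, since by flatness $f$ acts injectively on the nonzero module $C_t/I_t$.
\end{proof}

We end with the first case of the theorem, which shows how sharply height two differs from height one.

\begin{example}
Let $n=2$, so that $E_0=W(\overline{\F}_p)\powser{u_1}$. Every graded $E_*$-module of finite length has a free resolution of length two. Realizing the resolution by cofiber sequences shows that it is the homotopy of an $E$-module. By part (2) of the corollary, every module of finite length over $W(\overline{\F}_p)\powser{u_1}$ is a direct summand of both $E^0(BG)$ and $E^1(BG)$ for some finite $p$-group $G$. For odd $p$ the theorem also applies to the Smith--Toda complex $V(1)$, which is therefore a $K(2)$-local summand of the classifying space of a finite $p$-group. Both character maps $\Phi^0_G$ and $\Phi^1_G$ vanish on all of these summands.
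\end{example}

\end{document}
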